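\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}

\begin{document}

\title[A smooth Bochi--Ma\~n\'e theorem]{A smooth Bochi--Ma\~n\'e theorem for multi-frequency quasi-periodic operators via gluing of resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Schr\"odinger operators over a Diophantine translation of $\T^d$, $d\ge2$, we prove that the Lyapunov exponent at any energy in the spectrum can be made zero by an arbitrarily $C^\infty$-small change of the potential. Hence uniform positivity of the exponent, and localization with a uniform rate, fail for generic smooth potentials at arbitrarily large coupling. We also obtain the Bochi--Ma\~n\'e dichotomy in the $C^\infty$ topology for $\SL$ cocycles homotopic to a constant.
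\end{abstract}
\maketitle

\section{Introduction}

Let $v:\T^d\to\R$ be continuous and let $\alpha\in\T^d$ be rationally independent. We study the quasi-periodic Schr\"odinger operator
\begin{equation}\label{op}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad n\in\Z,
\end{equation}
whose spectrum $\Sigma(v)$ does not depend on the phase $x$. A cocycle $(\alpha,A)$ with $A:\T^d\to\SL$ has Lyapunov exponent
\[
L(A)=\lim_{n\to\infty}\frac1n\int\log\|A(x+(n-1)\alpha)\cdots A(x)\|\,dx .
\]
We write $L(v,E)$ for the exponent of the Schr\"odinger cocycle
\[
x\mapsto S(E-v(x)),\qquad S(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\]

The operator \eqref{op} has \emph{Anderson localization} if its exponentially decaying eigenfunctions form a basis. An eigenfunction with energy $E$ can decay like $e^{-c|n|}$ only if $L(v,E)\ge c$. So a localization theorem with a common rate of decay contains a positive lower bound for $L(v,\cdot)$ on the spectrum. A basic question is for which potentials large coupling produces such a bound.

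When the phase lies on the circle, much is known. For $C^2$ cosine-type potentials, localization at large coupling goes back to Sinai \cite{Sin87} and Fr\"ohlich--Spencer--Wittwer \cite{FSW90}; see also \cite{FV,WZ15}. For analytic potentials Eliasson \cite{Eli97} obtained pure point spectrum. Exponential decay at every Diophantine frequency, even for long-range operators on higher-dimensional lattices, was proved recently by Cao--Shi--Zhang \cite{CSZ}, by Wang--You--Zhou \cite{WYZ} for trigonometric polynomials, and by Li--Wang--You--Zhou \cite{LWYZ}. These results are perturbative, and they rely on the equation $v(x)=E$ having boundedly many solutions.

For $d\ge2$ the level sets of $v$ are hypersurfaces. The existing results can be sorted by regularity:

\begin{itemize}
\item Analytic and Gevrey potentials: For non-constant analytic $v$ and large $\lambda$, the exponent $L(\lambda v,E)$ is bounded below at all energies \cite{Her83,BG00,GS01,Bou05}, and localization holds for most frequencies \cite{BG00}. Klein \cite{Kle14} extended this to Gevrey potentials with a transversality condition.

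\item Continuous potentials: By the Bochi--Ma\~n\'e theorem \cite{Boc02}, a $C^0$-generic cocycle is uniformly hyperbolic or has zero exponent. See \cite{Fur97} for earlier discontinuity results and \cite{AD05} for Schr\"odinger operators.

\item Smooth potentials: Positive exponents are dense \cite{Avi11}, and there are lower bounds that allow exceptional frequencies or energies \cite{CS89,ShS15}. In the other direction, Wang and You \cite{WY13,WY18} constructed smooth one-frequency cocycles at which the exponent is discontinuous, and even drops to zero. Gevrey examples of discontinuity are given in \cite{GWYZ,XZ}. All of these examples are built for the purpose.
\end{itemize}

We show that with two or more frequencies the smooth case behaves like the continuous one. The collapse found by Wang and You in special examples takes place at \emph{every} potential and \emph{every} energy in its spectrum.

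\begin{theorem}\label{main}
Let $d\ge2$ and $\alpha\in DC$\footnote{Here $\alpha\in DC$ means that $\dist(\langle k,\alpha\rangle,\Z)\ge\gamma|k|^{-\tau}$ for some $\gamma>0$, $\tau\ge1$ and all $k\in\Z^d\setminus\{0\}$.}. Let $v\in C^\infty(\T^d,\R)$ and $E\in\Sigma(v)$. Then every $C^\infty$ neighborhood of $v$ contains a potential $v'$ with $L(v',E)=0$.
\end{theorem}

This applies, for instance, to $v=\lambda(\cos2\pi x_1+\cos2\pi x_2)$ with $\lambda$ as large as one likes. For generic potentials it has the following consequence.

\begin{corollary}\label{cor}
Let $d\ge2$ and $\alpha\in DC$. There is a residual set of $v\in C^\infty(\T^d,\R)$ such that for every rational $\lambda\neq0$:
\begin{enumerate}
\item $\{E:L(\lambda v,E)=0\}$ is a dense $G_\delta$ subset of $\Sigma(\lambda v)$;
\item for no $x\in\T^d$ and no $c>0$ does $H_{\lambda v,\alpha,x}$ have a basis of eigenfunctions that are all $O(e^{-c|n|})$.
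\end{enumerate}
\end{corollary}

Morse functions are generic, so the Morse condition does not help. The Schr\"odinger form is not essential either.

\begin{theorem}\label{cocycle}
Let $d\ge2$ and $\alpha\in DC$. Let $A\in C^\infty(\T^d,\SL)$ be homotopic to a constant and not uniformly hyperbolic. Then $A$ is a $C^\infty$ limit of cocycles with zero exponent. Consequently, in this homotopy class, $L$ is continuous in the $C^\infty$ topology exactly at the cocycles that are uniformly hyperbolic or have zero exponent, and these form a residual set.
\end{theorem}

The restriction $d\ge2$ cannot be dropped, in view of the lower bounds of Wang--Zhang \cite{WZ15} for one-frequency potentials that are $C^2$ close to a large cosine. Nor can the homotopy condition, since the exponent is continuous at smooth monotonic cocycles \cite{AK15}. We do not claim that the zero set of $L$ carries spectral measure, so Corollary \ref{cor} leaves room for localization with rates that depend on the eigenvalue.

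Let us describe the proof. Call $x$ a resonance if the Schur complement $g$ of a long box at its central site vanishes at $x$. Suppose that $g$ vanishes there to a very high order. Then a perturbation that is small in $C^r$ makes $g$ vanish on a large part of the base of a tower, and the exponent drops by a definite amount. This last step follows the ideas of Bochi \cite{Boc02} and Wang--You \cite{WY13}.

The main task is to create such a flat resonance near an arbitrary potential. If a second resonance, with Schur complement $h$, is placed far along the orbit of the first, then $g$ becomes $g-c/h$ with $c>0$ tiny. This is the familiar avoided crossing of \cite{Sin87,FSW90,FV}. We use it to cancel one term of the Taylor expansion of $g$. Each cancellation consumes resonances, and for $d\ge2$ their supply is unlimited, because they come in hypersurfaces. The signs needed for the cancellation are available because the gradient of an eigenvalue has mean zero in every energy window. No large deviation theorem is used. We argue by contradiction near an almost minimal value of $L$, where the Thouless formula provides the hyperbolicity that we need.

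\section{Thouless formula and determinant estimates}\label{s2}

For Theorem \ref{cocycle} we need a slightly more general base. Fix $q\ge1$ and let $X=\T^d\times\Z/q\Z$, with the product metric and Haar probability measure. We lift $\alpha$ to $\R^d$, and from now on the letter $\alpha$ stands for the element $(\alpha/q,1)\in X$. This translation is minimal, and for some $\sigma=\sigma(d,\tau)\in(0,1)$,
\begin{gather}
\dist(j\alpha,0)\ge C^{-1}|j|^{-\tau}\qquad(j\ne0),\label{dioph}\\
\Big|\frac1n\sum_{j=1}^n\varphi(x+j\alpha)-\int\varphi\Big|\le C\operatorname{Lip}(\varphi)\,n^{-\sigma}.\label{birk}
\end{gather}
The second bound follows by approximating $\varphi$ with trigonometric polynomials. Applying it to a bump function and decreasing $\sigma$, we may also assume that any $n$ consecutive points of an orbit are $n^{-\sigma}$-dense when $n$ is large.

We use the following standard facts; see \cite{DF}. The function $L(v,E)$ is upper semicontinuous on $C^0\times\R$. The set $\Sigma(v)$ is $1$-Lipschitz in $v\in C^0$ for the Hausdorff distance. The density of states $\mathcal N_v$ has support $\Sigma(v)$ and is weakly continuous in $v$. Finally, the Thouless formula holds:
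\begin{equation}\label{thouless}
L(v,z)=\int\log|z-E|\,d\mathcal N_v(E),\qquad z\in\mathbb C .
\end{equation}
Let $E\notin\Sigma(v)$ be real and let $E_1$ be a nearest point of $\Sigma(v)$. If $E$ lies outside the convex hull of $\Sigma(v)$, then \eqref{thouless} gives $L(v,E)\ge L(v,E_1)$. If $E$ lies in a gap whose other end is $E_2$, concavity gives
\begin{equation}\label{gap}
L(v,E)\ge\frac{|E-E_2|\,L(v,E_1)+|E-E_1|\,L(v,E_2)}{|E_1-E_2|}.
\end{equation}
In both cases $L(v,E_1)\le2L(v,E)$.

We absorb the energy into the potential and put $\mathcal Z=\{v\in C^\infty(X,\R):0\in\Sigma(v)\}$. All the theorems follow from the next statement.

\begin{proposition}\label{key}
Let $r\ge1$ be an integer, and let $\mathcal O\subset C^\infty(X,\R)$ be open for the $C^r$ norm, with $\mathcal O\cap\mathcal Z\ne\emptyset$. Then
$L_0:=\inf\{L(v,0):v\in\mathcal O\cap\mathcal Z\}$ is zero.
\end{proposition}

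Until Proposition \ref{key} is proved, \emph{we assume that $L_0>0$}. Set
\begin{equation}\label{m}
m=r+1+\lceil2r(\tau+1)/\sigma\rceil,\qquad s=m+1 .
\end{equation}
A constant is called \emph{structural} if it depends only on $d,\tau,r$. We put $\varepsilon=c_0L_0$, where $c_0>0$ is a small structural constant that will be fixed at the end.

\begin{lemma}\label{stable}
There are $v_*\in\mathcal Z$ and $t_0,\delta>0$ such that every smooth $v$ with $\|v-v_*\|_{C^r}<\delta$ satisfies
\begin{equation}\label{stab}
L_0-\varepsilon\le L(v,0)\le L(v,it)\le L_0+3\varepsilon\qquad(0\le t\le t_0).
\end{equation}
\end{lemma}

\begin{proof}
Take $v_*\in\mathcal O\cap\mathcal Z$ with $L(v_*,0)<L_0+\varepsilon$. By \eqref{thouless}, $L(v,it)$ decreases to $L(v,0)$ as $t\downarrow0$, and it is continuous in $v$ for $t>0$. This gives the last two inequalities.

For the first, take $\delta<1$ so small that $\mathcal O$ contains the $C^r$ ball of radius $2\sqrt\delta$ about $v_*$. Every $E\in\Sigma(v)$ with $|E|\le\sqrt\delta$ then has $L(v,E)\ge L_0$, because $v-E\in\mathcal O\cap\mathcal Z$. Moreover $\dist(0,\Sigma(v))\le\delta$. By \eqref{gap} and the sentence before it, $L(v,0)\ge(1-\sqrt\delta)L_0$.
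\end{proof}

For a finite interval $I\subset\Z$, let $H_I(x)$ be the restriction of $H_{v,\alpha,x}$ to $I$, and put $D_I=\det H_I$ and $G_I=H_I^{-1}$. The next lemma is the only source of hyperbolicity in the proof. It is a quantitative use of the link between \eqref{thouless} and log-H\"older bounds found by Craig and Simon \cite{CrS83}.

\begin{lemma}\label{det}
Let $\kappa\ge1$ and $c_0\le\sigma/(200\kappa)$. Let $\|v-v_*\|_{C^r}<\delta$ and let $n=|I|$ be large. If $\|G_I(x)\|\le n^\kappa$, then $|D_I(x)|\ge e^{L_0n/2}$. The threshold for $n$ is independent of $v$ and $x$.
\end{lemma}

\begin{proof}
Let $E_j$ be the eigenvalues of $H_I(x)$ and put $\phi(t)=n^{-1}\sum_j\log|E_j-it|$. For $t>0$,
\[
\phi'(t)=\frac1n\operatorname{Im}\operatorname{Tr}(H_I(x)-it)^{-1},\qquad
\partial_tL(v,it)=\int\operatorname{Im}(H_{v,\alpha,y}-it)^{-1}(0,0)\,dy .
\]
Cutting the two bonds at the ends of $I$ changes the resolvent by at most $4t^{-2}$ in trace norm, and the last integrand has Lipschitz constant at most $Ct^{-2}$. By \eqref{birk}, the two derivatives differ by at most $Cn^{-\sigma}t^{-2}$. Integrating from $+\infty$ gives
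\[
|\phi(t)-L(v,it)|\le Cn^{-\sigma}/t .
\]

Now take $t=n^{-\sigma/4}$. For large $n$, \eqref{stab} gives $\phi(t^2)\ge L_0-2\varepsilon$ and $\phi(t)-\phi(t^2)\le6\varepsilon$. Every eigenvalue contributes a nonnegative amount to $n(\phi(t)-\phi(t^2))$, and one with $|E_j|\le t^{3/2}$ contributes at least $\frac{\sigma}{12}\log n$. So there are at most $72\varepsilon n/(\sigma\log n)$ such eigenvalues. Each of them contributes at most $\kappa\log n$ to $n(\phi(t^2)-\phi(0))$, and every other eigenvalue contributes at most $t$. Therefore
\[
\phi(0)\ge L_0-2\varepsilon-72\kappa\varepsilon/\sigma-t\ge L_0/2 .\qedhere
\]
\end{proof}

Lemma \ref{det} will be applied a structural number of times, each time with a structural $\kappa$. No structural constant below depends on $c_0$, so $c_0$ can be chosen to suit all these applications.

A \emph{box} is an interval $\Lambda=[-l_-,l_+]$ with $l_\pm\ge1$. Its \emph{halves} are $\Lambda^-=[-l_-,-1]$ and $\Lambda^+=[1,l_+]$. When $H_{\Lambda^\pm}(x)$ are invertible, the Schur complement at the origin is
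\[
g_\Lambda(x)=v(x)-G_{\Lambda^-}(x)(-1,-1)-G_{\Lambda^+}(x)(1,1).
\]
We write $g_\Lambda(x,E)$ for the same function built from $v-E$. Let $\psi$ equal $1$ at the origin and $-G_{\Lambda^\pm}\delta_{\pm1}$ on $\Lambda^\pm$. Then
\begin{equation}\label{schur}
H_\Lambda\psi=g_\Lambda\delta_0,\quad D_\Lambda=D_{\Lambda^-}g_\Lambda D_{\Lambda^+},\quad|\psi(\pm l_\pm)|=|D_{\Lambda^\pm}|^{-1},\quad-\partial_Eg_\Lambda=\|\psi\|^2\ge1 .
\end{equation}
For $l<l'$, the resolvent identity gives
\begin{equation}\label{compare}
G_{[1,l']}(1,1)-G_{[1,l]}(1,1)=D_{[1,l]}^{-2}\,G_{[1,l']}(l+1,l+1),
\end{equation}
and there is a symmetric formula on the left.

In what follows $N$ is a large parameter. We write $N^{O(1)}$ for a quantity bounded by $N^B$, and $N^{-O(1)}$ for one bounded below by $N^{-B}$, with $B$ structural and $N$ large. We write $N^{-\infty}$ for a quantity that decays faster than every power of $N$. Two elementary facts will be used repeatedly, for potentials that are bounded in $C^s$.

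\begin{enumerate}
\item[(P1)] Suppose that $|I|$ and $\|G_I(x)\|$ are $N^{O(1)}$. Then the derivatives in $(x,E)$ of $G_I$ and of $\log|D_I|$, of orders $1$ to $s$, are $N^{O(1)}$. There is a structural $B$ such that a change of size $\theta\le N^{-B}$ in $x$, in $E$, or in $v\in C^s$ changes $\|G_I\|$ and $|D_I|$ by a factor of at most $2$, and changes the derivatives of $G_I$ of order at most $m$ by $N^{O(1)}\theta$.
\item[(P2)] Suppose that $\Lambda\subset\Lambda'$ are boxes whose four halves are as in (P1), and that $|D_{\Lambda^\pm}(x)|^{-1}=N^{-\infty}$. Then the derivatives of $g_{\Lambda'}-g_\Lambda$ at $(x,0)$ of order at most $s$ are $N^{-\infty}$.
\end{enumerate}
The first follows by differentiating the resolvent and from the Neumann series. The second follows from the first and \eqref{compare}.

\section{Resonant systems and gluing}\label{s3}

\begin{definition}
A \emph{resonant system} is given by an unbounded set of \emph{sizes} $N$ and, for each size, the following data: a smooth potential $v$ with $\|v-v_*\|_{C^s}\le\delta/2+o(1)$, points $x_1,\dots,x_Q\in X$ with $Q$ structural, and boxes $\Lambda_1,\dots,\Lambda_Q$. With $g_i=g_{\Lambda_i}$, we require that
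\begin{enumerate}
\item[(R1)] $|\Lambda_i|$ and $\|G_{\Lambda_i^\pm}(x_i)\|$ are $N^{O(1)}$, and $|D_{\Lambda_i^\pm}(x_i)|^{-1}=N^{-\infty}$;
\item[(R2)] $\dist(x_i,x_{i'}+j\alpha)\ge N^{-O(1)}$ whenever $j\in\Lambda_{i'}$ and $(i',j)\ne(i,0)$;
\item[(R3)] $g_i(x_i)=0$.
\end{enumerate}
The \emph{jet} at $x_i$ is the Taylor polynomial of degree $m$ of $y\mapsto g_i(x_i+y)$. The \emph{gradient} at $x_i$ is $\nabla g_i(x_i)$.
\end{definition}

By (P1), the coefficients of the jets are $N^{O(1)}$. A resonant system remains one if we discard some points, or replace $N$ by $N^K$ with $K$ structural. We begin with three ways of modifying a system.

\begin{lemma}\label{bump}
Assume \textup{(R2)}, and let $P_1,\dots,P_Q$ be polynomials of degree at most $m$ with coefficients bounded by $\theta$. There is a smooth $\varphi$ with $\|\varphi\|_{C^s}\le N^{O(1)}\theta$ such that, for $x$ near $x_i$, replacing $v$ by $v+\varphi$ leaves $H_{\Lambda_i^\pm}(x)$ unchanged and adds $P_i(x-x_i)$ to $g_i(x)$. The exponent depends only on $s$ and the exponent in \textup{(R2)}.
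\end{lemma}

\begin{proof}
Let $\rho$ be a quarter of the lower bound in (R2). Take $\varphi=\sum_i\chi((x-x_i)/\rho)P_i(x-x_i)$, where $\chi$ is a fixed smooth function that is supported in the unit ball and equals $1$ near $0$.
\end{proof}

The next lemma is the only place where $d\ge2$ is used.

\begin{lemma}\label{split}
Let $P$ and $B_1$ be structural. Suppose that \textup{(R1)} holds and $|\nabla g_i(x_i)|\ge N^{-O(1)}$ for all $i$. There is a structural $B_2$, determined by $B_1$ and the exponents in these hypotheses, with the following property. If $|g_i(x_i)|\le N^{-B_2}$ for all $i$, then each $x_i$ can be replaced by $P$ points carrying the box $\Lambda_i$ so that the result is a resonant system with the same potential. The gradients at these points are within $N^{-B_1}$ of $\nabla g_i(x_i)$.
\end{lemma}

\begin{proof}
By (P1) there is a radius $\rho=N^{-B}$, with $B$ structural, such that (R1) holds throughout $B(x_i,\rho)$ and $\nabla g_i$ varies there by less than $\min(N^{-B_1},|\nabla g_i(x_i)|/100)$. If $B_2$ is large, the zero set of $g_i$ in this ball contains a graph over a $(d-1)$-dimensional disc of radius $\rho/2$. Since $d\ge2$, this graph is a connected set of diameter at least $\rho$.

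Choose the new points on these graphs one after another. Each must avoid the balls of radius $\rho N^{-B'}$ about the points $x'+j\alpha$, where $x'$ has already been chosen and $|j|\le\max_i|\Lambda_i|$. For a large structural $B'$ the diameters of these balls add up to less than $\rho$, so the choice is possible. Together with \eqref{dioph}, this gives (R2).
\end{proof}

\begin{lemma}\label{enlarge}
Consider a resonant system, and boxes $\Lambda_i'\supset\Lambda_i$ whose halves have lengths between $N/2$ and $N^{O(1)}$. Suppose that \textup{(R2)} holds for the $\Lambda_i'$. Then, after a change of $v$ that is $o(1)$ in $C^s$, the same points with the boxes $\Lambda'_i$ form a resonant system with the same jets. Moreover, every half $I$ of $\Lambda_i'$ satisfies $|D_I(x_i)|\ge e^{L_0|I|/2}$.
\end{lemma}

\begin{proof}
Let $B$ be a large structural constant. The matrices $H_{(\Lambda_i')^\pm}(x_i)$ have $N^{O(1)}$ eigenvalues in all. So there is $\omega\in[0,N^{-B}]$ such that $-\omega$ has distance at least $N^{-B-O(1)}$ from all of them. For the potential $v+\omega$ the new Green's functions are $N^{O(1)}$, and Lemma \ref{det} bounds the determinants.

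By (P1) and (P2), the new jets differ from the old ones by $N^{O(1)-B}+N^{-\infty}$, where the $O(1)$ does not depend on $B$. Restore them by Lemma \ref{bump}, applied to the boxes $\Lambda_i'$. The exponent in that lemma is also independent of $B$, so the correction is $o(1)$ in $C^s$ when $B$ is large.
\end{proof}

We now come to the central construction. It spends one resonance to change the jet of another by an amount that is not small.

\begin{proposition}\label{glue}
Consider a resonant system with $Q\ge2$ points, and let $\xi$ be the gradient at $x_2$. Let $1\le j\le m$ and $1\le|\lambda|\le N^{O(1)}$, with $\lambda>0$ if $j$ is odd. Then there is a resonant system of larger size with $Q-1$ points, corresponding to $x_1,x_3,\dots,x_Q$, such that:
\begin{enumerate}
\item the jets at $x_3,\dots,x_Q$ are unchanged;
\item the jet at $x_1$ is the old jet plus $\lambda\langle\xi,y\rangle^j$, modulo terms of degree greater than $j$.
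\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: placing two resonances on one orbit.}
Denote the given size by $N_0$ and put $N=\lceil N_0^K\rceil$, with $K$ large and structural. Choose $k\in[N,2N]$ with $\dist(x_1+k\alpha,x_2)\le N^{-\sigma}$, and replace $x_2$ by $x_1+k\alpha$. Then move $x_3,\dots,x_Q$ in turn, each by at most $N^{-\sigma}$, so that
\[
\dist(x_i,x_{i'}+n\alpha)\ge N^{-\sigma-5}\qquad(i\ge3,\ i'<i,\ |n|\le N^4).
\]
This is possible by a comparison of volumes. For large $K$, (R1) and (R2) survive these moves, and the jets change by $N_0^{O(1)}N^{-\sigma}$. We restore the jets by Lemma \ref{bump}, applied at size $N_0$. The cost in $C^s$ is $N_0^{O(1)}N^{-\sigma}=o(1)$.

Now regard the system as having size $N$, and take the boxes
\[
\Lambda_1'=[-N^4,k-1],\qquad\Lambda_2'=[-k+1,N^4],\qquad\Lambda_i'=[-N^4,N^4]\quad(i\ge3).
\]
They satisfy (R2), by \eqref{dioph} and the choice of the points. So Lemma \ref{enlarge} applies, and we may assume that these are the boxes of the system.

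\emph{Step 2: joining the boxes.}
Put
\[
F(y)=g_1(x_1+y),\qquad h(y)=g_2(x_2+y),\qquad c(y)=D_{[1,k-1]}(x_1+y)^{-2}.
\]
Then $e^{-CN}\le c(0)\le e^{-L_0(N-1)}$. By (P1), the Taylor coefficients of $h$ and of $c/c(0)$ up to degree $m$ are $N^{O(1)}$. Choose a real $a$ with
\[
(-a)^{j+1}=c(0)/\lambda .
\]
This is possible because $\lambda>0$ when $j$ is odd, and we have $e^{-CN}\le|a|=N^{-\infty}$. Use Lemma \ref{bump} to add the constant $a$ to $h$, leaving $F$, $c$ and the other $g_i$ unchanged.

Let $\Lambda=[-N^4,k+N^4]$. The Schur complement of $H_{\Lambda^+}(x_1+y)$ at the site $k$ is $a+h(y)$. By \eqref{compare}, for small $y$,
\[
g_\Lambda(x_1+y)=F(y)-\frac{c(y)}{a+h(y)}
=F(y)+\lambda\,\frac{c(y)}{c(0)}\sum_{i\ge0}(-a)^{j-i}h(y)^i .
\]
Recall that $h(y)=\langle\xi,y\rangle+O(|y|^2)$. The terms with $i>j$ do not affect the Taylor polynomial of degree $j$. The term $i=j$ contributes exactly $\lambda\langle\xi,y\rangle^j$ to it. The terms with $i<j$ contribute a polynomial with coefficients $N^{-\infty}$, which we cancel by applying Lemma \ref{bump} once more, at $x_1$. Thus (1) and (2) hold once we discard $x_2$ and give $x_1$ the box $\Lambda$.

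\emph{Step 3: the new size.}
Conditions (R2) and (R3) are clear. By the Schur complement formula at the site $k$,
\[
\|G_{\Lambda^+}(x_1)\|\le N^{O(1)}/|a|\le e^{CN},\qquad|D_{\Lambda^+}(x_1)|\ge|a|\,e^{L_0N^4/2}.
\]
All the other halves have Green's functions $N^{O(1)}$ and determinants at least $e^{L_0N^4/2}$. Hence (R1) holds with the size $N'=e^{N^2}$.
\end{proof}

\section{Resonances in all directions}\label{s4}

Proposition \ref{glue} has a sign restriction in odd degree, so we need resonances whose gradients do not lie in a half-space. We say that a group of points in a system is \emph{balanced} if their gradients $\xi_i$ satisfy
\[
\max_i\langle e,\xi_i\rangle\ge N^{-O(1)}\qquad\text{for all unit vectors }e\in\R^d .
\]

\begin{proposition}\label{supply}
For every structural $P$ there is a resonant system made of $P$ disjoint balanced groups.
\end{proposition}

Let $E_j(x)$ and $\psi_j(x)$ be the eigenvalues and normalized eigenvectors of $H_{[1,n]}(x)$. The eigenvalues of a Jacobi matrix are simple, so $E_j$ is smooth, and $|\nabla E_j|\le\|\nabla v\|_\infty$. On triples $(x,j,p)\in X\times[1,n]\times[1,n]$ we define the probability measure
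\[
d\mu=n^{-1}|\psi_j(x)(p)|^2\,dx .
\]
Given $\kappa$, a triple is \emph{good} if $\sqrt n+1<p<n-\sqrt n$ and $E_j(x)$ has distance at least $n^{-\kappa}$ from the spectra of $H_{[1,p-1]}(x)$ and $H_{[p+1,n]}(x)$. Otherwise it is \emph{bad}.

To a good triple we attach the point $y=x+p\alpha$ and the box $\Lambda=[1-p,n-p]$. By \eqref{schur} and implicit differentiation,
\begin{equation}\label{grad}
g_\Lambda(y,E_j)=0,\qquad\nabla g_\Lambda(y,E_j)=|\partial_Eg_\Lambda(y,E_j)|\,\nabla E_j(x),\qquad|\partial_Eg_\Lambda|\ge1 .
\end{equation}
If $\kappa$ is structural and $\|v-E_j-v_*\|_{C^r}<\delta$, then Lemma \ref{det} shows that $y$ and $\Lambda$ satisfy (R1) for the potential $v-E_j$, with size $n$.

The next lemma combines spectral averaging \cite{SW86} with independent local variations of the potential, as in \cite{Cha08}.

\begin{lemma}\label{good}
There is a structural $\kappa$ with the following property. For large $n$, every smooth $v$ has a smooth perturbation $\tilde v$ with $\|\tilde v-v\|_{C^s}\le1/n$ for which $\mu(\textup{bad})\le3n^{-1/2}$.
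\end{lemma}

\begin{proof}
Put $\rho=n^{-\tau-1}$. Cover $X$ by balls $B(z,\rho)$ whose doubles have bounded overlap. Let $\chi_z$ equal $1$ on $B(z,\rho)$ and be supported in $B(z,2\rho)$, with $\|\chi_z\|_{C^s}\le C\rho^{-s}$. Put $\tilde v=v+\sum_z\omega_z\chi_z$, where the $\omega_z$ are independent and uniform in $[0,\theta]$, with $\theta=\rho^sn^{-2}$.

Fix $x$ and $p$, and choose $z$ with $x+p\alpha\in B(z,\rho)$. By \eqref{dioph}, the variable $\omega_z$ enters $H_{[1,n]}(x)$ only at the site $p$. So the $n^{-\kappa}$-neighborhood $W$ of the spectra of $H_{[1,p-1]}(x)$ and $H_{[p+1,n]}(x)$ does not depend on $\omega_z$. For a self-adjoint matrix $M$, the spectral averaging formula states that
\[
\int_\R\langle\delta_p,1_W(M+\omega\langle\delta_p,\cdot\rangle\delta_p)\delta_p\rangle\,d\omega=|W| .
\]
Hence the expectation of $\sum_j|\psi_j(p)|^21_W(E_j)$ is at most $2n^{1-\kappa}/\theta$, which is at most $1/n$ for a suitable structural $\kappa$. Average over $x$ and $p$, and choose a realization that does not exceed the mean. The values of $p$ near the two ends have $\mu$-measure at most $(2\sqrt n+2)/n$.
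\end{proof}

\begin{proof}[Proof of Proposition \ref{supply}]
\emph{Step 1: linearly independent gradients.}
Apply Lemma \ref{good} to $v_*$. As $n\to\infty$, the distribution of $E_j$ under $\mu$ tends weakly to $\mathcal N_{v_*}$, whose support contains $0$. So for all large $n$ there is a good triple with $|E_j|<\delta/2$. It gives a resonant system of size $N=n$ with one point and with potential $\tilde v-E_j$.

By Lemma \ref{bump} we can make its gradient at least $N^{-O(1)}$ in norm. By Lemma \ref{split} we can then replace the point by $d$ points. Let $M$ be the matrix of their gradients, and let $B$ be large and structural. Lemma \ref{bump} allows us to replace $M$ by $M+t\,\mathrm{Id}$ for any $t\in[0,N^{-B}]$. Since $\det(M+t\,\mathrm{Id})$ is a monic polynomial in $t$, it is at least $N^{-O(1)}$ in absolute value for some such $t$. We obtain a system with $d$ points in which
\begin{equation}\label{indep}
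\max_i|\langle e,\nabla g_i(x_i)\rangle|\ge N^{-B_0}\qquad\text{for all unit vectors }e,
\end{equation}
with $B_0$ structural.

\emph{Step 2: choice of an energy window.}
Let $n=\lceil N^K\rceil$, with $K$ large and structural, and apply Lemma \ref{good} to the potential of this system. From now on all objects refer to the resulting potential $\tilde v$. In Steps 2 and 3, the exponents in $N^{\pm O(1)}$ are independent of $K$ and of the number $w$ introduced below.

By (P1) there is a radius $\rho=N^{-O(1)}$ with the following properties. For $y\in\Omega_i:=B(x_i,\rho)$ and $|E|\le\rho$, the bounds (R1) hold for $\Lambda_i$, and $\nabla g_i(y,E)$ is within $N^{-B_0}/2$ of the gradient in \eqref{indep}. Also $|g_i(x_i,0)|\le N^{O(1)}/n$.

Let $\rho_1=\rho N^{-B}$, with $B$ large, structural and independent of $K$. Divide $[-\rho_1,\rho_1]$ into equal intervals of length $w$, where $w$ is comparable to a large structural power of $1/n$, to be fixed in Step 4. By Markov's inequality, one of these intervals $J$ satisfies
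\begin{equation}\label{window}
\mu(E_j\in J)\le N^{O(1)}w,\qquad\mu(\text{bad},\ E_j\in J)\le N^{O(1)}n^{-1/2}w .
\end{equation}
Let $E_J$ be its center.

\emph{Step 3: both signs occur.}
Fix a unit vector $e$, and let $i$ attain the maximum in \eqref{indep}. On $\Omega_i$, the function $g_i(\cdot,E_J)$ is monotone in the direction $e$, with slope between $N^{-B_0}/2$ and $N^{O(1)}$ in absolute value. For large $B$ and $K$, it changes sign on every segment of length $\rho$ and direction $e$ whose midpoint lies in $B(x_i,\rho_1)$. Hence
\[
Y=\{y\in\Omega_i:|g_i(y,E_J)|\le w/4\}\quad\text{has measure at least }N^{-O(1)}w .
\]

Let $x+p\alpha\in Y$ with $\sqrt n+1<p<n-\sqrt n$. Take the vector $\psi$ of \eqref{schur} for the box $\Lambda_i$ and the energy $E_J$, and center it at $p$. It is supported well inside $[1,n]$, and
\[
\psi(p)=1,\qquad\|\psi\|\le N^{O(1)},\qquad\|(H_{[1,n]}(x)-E_J)\psi\|\le w/4+N^{-\infty}.
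\]
If $\Pi=1_J(H_{[1,n]}(x))$, then $\|(1-\Pi)\psi\|\le2/3$. Thus $|\langle\Pi\delta_p,\psi\rangle|\ge1/3$, and $\|\Pi\delta_p\|\ge N^{-O(1)}$. Integrating over $x$ and summing over $p$ gives
\[
\mu(E_j\in J,\ x+p\alpha\in\Omega_i)\ge N^{-O(1)}w .
\]
By \eqref{window}, for large $K$ the same bound holds if we count only good triples. For such a triple, (P2) shows that the first derivatives of $g_\Lambda$ and $g_i$ at $(x+p\alpha,E_j)$ differ by $N^{-\infty}$. So \eqref{grad} gives $|\langle e,\nabla E_j(x)\rangle|\ge N^{-O(1)}$. Consequently
\[
\int1_J(E_j)\,|\langle e,\nabla E_j\rangle|\,d\mu\ge N^{-O(1)}w .
\]

On the other hand, let $\Phi$ be a primitive of $1_J$. Since $X$ has no boundary,
\[
\int1_J(E_j)\,\nabla E_j\,d\mu=\frac1n\sum_j\int_X\nabla(\Phi\circ E_j)\,dx=0 .
\]
So the positive part of $1_J(E_j)\langle e,\nabla E_j\rangle$ has integral at least $N^{-O(1)}w$. By \eqref{window}, the bad triples contribute less than half of this when $K$ is large. Using the first bound in \eqref{window}, we find a good triple with $E_j\in J$ and $\langle e,\nabla E_j(x)\rangle\ge\theta$, where $\theta=N^{-O(1)}$ does not depend on $e$. We fix $K$ so large that, in addition, $\theta\ge n^{-1/2}$.

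\emph{Step 4: conclusion.}
Consider the vectors $\nabla E_j(x)$ of norm at least $\theta$ that come from good triples with $E_j\in J$. By Step 3, their convex hull contains the open ball of radius $\theta$ about $0$. By Carath\'eodory's theorem, at most $2d(d+1)$ of them have a convex hull that contains the $2d$ points at distance $\theta/2$ from $0$ on the coordinate axes. By \eqref{grad}, the gradients $\xi$ of the corresponding Schur complements satisfy $|\xi|\ge\theta$ and $\max\langle e,\xi\rangle\ge\theta/(2\sqrt d)$ for every unit vector $e$.

Now pass to the single potential $\tilde v-E_J$ and the size $n$. This changes the values and gradients of these Schur complements by $n^{O(1)}w$, with an exponent independent of $w$. If $w$ is a sufficiently large power of $1/n$, then Lemma \ref{split} applies with $B_1=1$. It replaces each of the chosen points by $P$ points, and so produces $P$ balanced groups.
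\end{proof}

\section{Proof of Theorem \ref{main}}

We first combine Sections \ref{s3} and \ref{s4} to obtain a flat resonance.

\begin{proposition}\label{flat}
There is a resonant system with one point whose jet is zero.
\end{proposition}

\begin{proof}
Fix a finite set $\Xi\subset\R^d$ such that, for each $1\le j\le m$, the polynomials $\langle\xi,y\rangle^j$ with $\xi\in\Xi$ span the homogeneous polynomials of degree $j$. Start from Proposition \ref{supply} with $P=4m|\Xi|+1$. Sizes only increase under gluing, so all bounds of the form $N^{\pm O(1)}$ persist in what follows.

The convex hull of the gradients $\xi_i$ of a balanced group contains a ball of radius $N^{-O(1)}$ about $0$. So every vector of norm $N^{O(1)}$ can be written as $\sum_i\lambda_i\xi_i$ with $1\le\lambda_i\le N^{O(1)}$. Applying Proposition \ref{glue} with $j=1$ to each point of the group, we can therefore give a point outside the group any prescribed gradient of norm $N^{O(1)}$. In this way we produce, for each $1\le j\le m$ and each $\xi\in\Xi$, two points with gradients exactly $\xi$ and $-\xi$. We keep one further point $x_0$.

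Suppose that the jet at $x_0$ has no terms of degree less than $j$. This is true for $j=1$ by (R3). Write its part of degree $j$ as $-\sum_{\xi\in\Xi}\beta_\xi\langle\xi,y\rangle^j$ with $|\beta_\xi|\le N^{O(1)}$, and put $\beta=1+\max_\xi|\beta_\xi|$. We have
\[
\beta_\xi\langle\xi,y\rangle^j=(\beta_\xi+\beta)\langle\xi,y\rangle^j+(-1)^{j+1}\beta\,\langle-\xi,y\rangle^j ,
\]
and both coefficients on the right are admissible in Proposition \ref{glue}. Gluing to $x_0$ the $2|\Xi|$ points reserved for the degree $j$ therefore removes the terms of degree $j$, and leaves the lower ones zero. After $m$ such rounds the jet at $x_0$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $v$, $x_0$ and $g=g_\Lambda$ be given by Proposition \ref{flat}. Put
\[
\eta=N^{-K},\qquad T=\lceil\eta^{-2/\sigma}\rceil,\qquad\rho=T^{-\tau-1},
\]
with $K$ large and structural, so that in particular $\Lambda\subset[-T,T]$. Since the jet vanishes, (P1) and Taylor's formula show the following. For every potential $v+\omega$ with constant $0\le\omega\le\eta^{m+1}$, the bounds (R1) hold on $B(x_0,\eta)$, and
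\begin{equation}\label{small}
\|g\|_{C^r(B(x_0,\eta))}\le N^{O(1)}\eta^{m+1-r}\le\eta^{m-r}.
\end{equation}

\emph{Step 1: a tower.}
Choose a maximal set $Y\subset B(x_0,\eta/2)$ such that
\[
\dist(y,y'+j\alpha)\ge4\rho\qquad(y,y'\in Y,\ |j|\le3T,\ (y',j)\ne(y,0)).
\]
For $y=y'$ this condition holds automatically, by \eqref{dioph}. Let $U$ be the union of the closed balls of radius $\rho$ about the points of $Y$, and let $U'$ be the union of the open balls of radius $2\rho$. Then $U'\subset B(x_0,\eta)$, and $U'+j\alpha$ is disjoint from $U'$ for $0<|j|\le3T$.

Every orbit meets $B(x_0,\eta/2)$ within time $T$. By maximality, $X$ is therefore covered by the balls $B(y+j\alpha,4\rho)$ with $y\in Y$ and $|j|\le4T$. Hence $|U|\ge4^{-d}/(9T)$.

\emph{Step 2: good phases in the base.}
Let $\kappa$ be a large structural constant. For each $x$, the proportion of $\omega\in[0,\eta^{m+1}]$ for which $G_{[1,T]}(x)$ or $G_{[-T,-1]}(x)$ has norm greater than $T^\kappa$ is at most $4T^{1-\kappa}\eta^{-m-1}\le1/2$. By Fubini's theorem we can fix $\omega$ such that, for the potential $v+\omega$, the compact set
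\[
U_0=\{x\in U:\|G_{[1,T]}(x)\|\le T^\kappa,\ \|G_{[-T,-1]}(x)\|\le T^\kappa\}
\]
has measure at least $4^{-d}/(18T)$. By Lemma \ref{det}, both determinants are at least $e^{L_0T/2}$ in absolute value on $U_0$.

\emph{Step 3: flattening.}
Let $g$ and $g_T=g_{[-T,T]}$ refer to $v+\omega$. Choose a smooth $\chi$ that equals $1$ on $U$ and is supported in $U'$, with $\|\chi\|_{C^r}\le C\rho^{-r}$. Choose a smooth $\chi_0$ that equals $1$ on $U_0$ and is supported in the $T^{-\kappa-1}$-neighborhood of $U_0$, with $\|\chi_0\|_{C^r}\le CT^{(\kappa+1)r}$. That neighborhood lies in $U'$, and both Green's functions have norm at most $2T^\kappa$ on it. Define
\[
v'=v+\omega-\chi g-\chi_0(g_T-g).
\]
By \eqref{small} and \eqref{m}, $\|\chi g\|_{C^r}\le C\rho^{-r}\eta^{m-r}=o(1)$. By (P2), $\|\chi_0(g_T-g)\|_{C^r}=N^{-\infty}$. So $v'$ is smooth and $\|v'-v_*\|_{C^r}<\delta$ for large $N$.

Let $x\in U_0$. The points $x+j\alpha$ with $0<|j|\le T$ lie outside $U'$. Passing from $v+\omega$ to $v'$ therefore changes $H_{[-T,T]}(x)$ only at the origin, where it subtracts $g_T(x)$. The Schur complement thus becomes zero. By \eqref{schur}, there is a vector $\psi$ supported in $[-T,T]$, with $\psi(0)=1$, such that $H_{v',\alpha,x}\psi$ is supported at $\pm(T+1)$ and has norm at most $2e^{-L_0T/2}$.

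\emph{Step 4: the contradiction.}
The visits of a typical orbit to $U_0$ have frequency $|U_0|$ and are more than $3T$ apart. The corresponding vectors $\psi$ have disjoint supports, and so do their images under the operator. By the min-max principle in long intervals,
\[
\mathcal N_{v'}\big([-2e^{-L_0T/2},2e^{-L_0T/2}]\big)\ge|U_0|\ge\frac{4^{-d}}{18T}.
\]
Now \eqref{stab} and \eqref{thouless} give
\[
4\varepsilon\ge L(v',it_0)-L(v',0)=\int\log\frac{|E-it_0|}{|E|}\,d\mathcal N_{v'}(E)\ge\frac{4^{-d}}{18T}\Big(\frac{L_0T}{2}+\log\frac{t_0}{2}\Big).
\]
Letting $N\to\infty$, we get $c_0\ge4^{-d}/144$. We are free to choose $c_0$ smaller than this, and small enough for all the applications of Lemma \ref{det}. Hence $L_0>0$ is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove it on $X$, for any $q$, and we may assume that $E=0$. The set $\mathcal Z$ is closed in $C^\infty(X,\R)$, so it is a Baire space. For each $k\ge1$, the set $\{v\in\mathcal Z:L(v,0)<1/k\}$ is relatively open by upper semicontinuity. It is dense by Proposition \ref{key}, because the $C^r$ balls, $r\ge1$, form a base of the $C^\infty$ topology. The intersection of these sets is therefore dense in $\mathcal Z$.
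\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For rational $c$ and integers $k,l\ge1$, consider the set of $v$ such that either $\dist(c,\Sigma(v))>1/k$, or $L(v,E)<1/l$ for some $E$ with $|E-c|<2/k$. This set is open, and it is dense by Theorem \ref{main}. Let $\mathcal G$ be the intersection of all these sets.

If $v\in\mathcal G$, then every point of $\Sigma(v)$ is a limit of energies with arbitrarily small exponent. By the remark after \eqref{gap}, these energies can be taken in $\Sigma(v)$. So each set $\{E\in\Sigma(v):L(v,E)<1/l\}$ is open and dense in $\Sigma(v)$. Since $L$ is positive off the spectrum, Baire's theorem gives (1) for $v$.

By Furman's theorem \cite{Fur97}, for every phase the $n$-step transfer matrices have norm at most $e^{(L(v,E)+o(1))n}$. So an eigenfunction that is $O(e^{-c|n|})$ has $L(v,E)\ge c$. The eigenvalues of a basis of eigenfunctions are dense in $\Sigma(v)$, while the open set $\{E:L(v,E)<c\}$ meets $\Sigma(v)$. This gives (2) for $v$. Finally, intersect the residual sets $\lambda^{-1}\mathcal G$ over rational $\lambda\ne0$.
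\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
A direct computation shows that every matrix in $\SL$ with $a_{22}\ne0$ factors as
\[
\begin{pmatrix}a_{11}&a_{12}\\a_{21}&a_{22}\end{pmatrix}
=S\Big(\frac{a_{12}-1}{a_{22}}\Big)\,S(-a_{22})\,S\Big(-\frac{a_{21}+1}{a_{22}}\Big).
\]
By subdividing a smooth homotopy from the identity to $A$, we can write $A$ as a finite product of smooth maps that are uniformly close to the identity. Hence $A(x)=S(t_{q-1}(x))\cdots S(t_0(x))$ for some $q$ and some smooth functions $t_i$.

Define $v$ on $X=\T^d\times\Z/q\Z$ by $v\big((x,0)+i\alpha\big)=-t_i(x)$ for $0\le i<q$. The $q$-th iterate of the Schr\"odinger cocycle of $v$ at energy $0$, restricted to $\T^d\times\{0\}$, is the given cocycle. By Johnson's theorem \cite{Joh86}, an energy lies outside the spectrum exactly when its Schr\"odinger cocycle is uniformly hyperbolic. Thus $0\in\Sigma(v)$. Theorem \ref{main}, in the form proved above, gives $v'$ arbitrarily close to $v$ with $L(v',0)=0$. The corresponding product $A'$ is $C^\infty$ close to $A$, and $L(A')=qL(v',0)=0$.

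It follows that $L$ is discontinuous at every cocycle in the class that has positive exponent and is not uniformly hyperbolic. It is continuous on the open set of uniformly hyperbolic cocycles and, by upper semicontinuity, on its own zero set. The union of these two sets is a $G_\delta$, and we have just shown that it is dense.
\end{proof}

\end{document}
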